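\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\bU}{\mathbb U}\newcommand{\bV}{\mathbb V}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}\newcommand{\fe}{\mathfrak e}\newcommand{\rd}{{\rm d}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}\newcommand{\lea}{\lessapprox}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}[section]
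\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Bulk universality for random quantum circuits\\ and many-body Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a chain of $L$ spins of dimension $q$, and the unitary operator obtained by applying an independent Haar distributed gate to each pair of neighbouring spins. For every fixed $L$ we prove that, as $q\to\infty$, its eigenvalues have the statistics of the circular unitary ensemble on the scale $q^{-L}$ of their spacing. We also prove bulk universality and the local semicircle law for Hamiltonians $\sum_\alpha Y_\alpha\otimes b_\alpha$ under a spectral gap condition. Here the $Y_\alpha$ are $q\times q$ GUE matrices and the $b_\alpha$ are deterministic matrices whose size may be any fixed power of $q$. These $N\times N$ matrices can depend on as few as $N^\e$ random variables.
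\end{abstract}

\section{Introduction}

Wigner introduced random matrices to describe the energy levels of heavy nuclei. The underlying hypothesis is that the local level statistics of a complicated many-body system depend only on its symmetry class. The mathematical theory has concentrated on matrices with many independent entries. Erd\H os, Yau and Yin \cite{EYY} proved bulk universality for entries with comparable variances, and a local semicircle law under a spectral condition on the doubly stochastic matrix of variances. Universality has since been established for correlated entries \cite{AEK,EKS}, for band matrices \cite{YY,DYYY} and for random regular graphs \cite{BH,HHW,OAI}. In all these models, an $N\times N$ matrix is built from at least of order $N$ random variables.

A many-body Hamiltonian is very different. Its dimension is exponential in the number of particles, while its interactions involve only a few particles at a time. The number of parameters is therefore much smaller than the number of levels. French and Wong \cite{FW} and Bohigas and Flores \cite{BF} introduced random two-body ensembles in order to test Wigner's hypothesis in this situation, and the numerical evidence supports it. A basic model with spatial structure is the random Floquet circuit of Chan, De Luca and Chalker \cite{CDC}, a chain of $L$ spins of large dimension $q$ with Haar gates between neighbours. They computed its spectral form factor at fixed time as $q\to\infty$; see \cite{BKP} for dual-unitary circuits. For spin Hamiltonians there are theorems on the global density of states \cite{ES,KLW} and on the absence of outliers \cite{CGvH}. These results concern energy scales far above the level spacing.

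In this paper we prove that the eigenvalues of the random Floquet circuit converge to the sine process, for every fixed $L$. The circuit has $(L-1)q^4$ parameters and $q^L$ eigenvalues. We also prove universality for a class of Hamiltonians that includes a central spin coupled to $L$ other spins by random two-body interactions. The assumptions for this class are the noncommutative versions of the normalization and the spectral condition of \cite{EYY}. To our knowledge, these are the first proofs of bulk universality for few-body models with fewer parameters than levels. The number of parameters must be a positive power of the dimension, so $q=2$, $L\to\infty$ is not covered. Nor do we treat nearest-neighbour \emph{Hamiltonian} chains, or entries that are not Gaussian or Haar.

The main obstacle is the self-energy. For $H=\sum_a\xi_aA_a$ with Green's function $G=(H-z)^{-1}$, local laws usually rest on the concentration of $\sum_aA_aGA_a$. But $\im G$ has effective rank $N\im z$. With few terms and small $\im z$, the matrix $\sum_aA_a(\im G)A_a$ has effective rank much smaller than $N$, and it is not close in norm to its mean. We instead compress the $A_a$ to a spectral window and prove that the compressed matrices form a quantum expander, in the sense of \cite{Ha}. By interpolation, expansion gives a small gain in every Schatten norm whenever two Gaussian contractions cross. This gain is enough to reproduce the expansion in a narrower window. After a bounded number of steps the window contains few levels, and the remaining randomness acts on it like a GUE matrix.

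We use several known ideas. Following the resolvent along characteristics is by now standard \cite{HL,SW,CEH,YY}. Schatten interpolation was used in such a flow by Lai and Yang \cite{LY}. Crossings measure the distance from freeness in \cite{BBvH}, whose estimates need more than $N$ Gaussian variables. The suppression of crossings in narrow windows is predicted by the eigenstate thermalization hypothesis in the form of \cite{FK}. On the initial scale we use the polynomial method of \cite{CGTvH,CGvH}. On the final scale we use Dyson Brownian motion \cite{LSY} and a Green's function comparison in the spirit of \cite{EYY}.

\section{Main results}

The \emph{sine process} is the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$. It is the bulk limit of the Gaussian and circular unitary ensembles (GUE and CUE). Point processes converge in distribution for the vague topology. The entries of a $q\times q$ GUE matrix have variance $1/q$.

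Let $N=q^L$. Let $g_1,\dots,g_{L-1}$ be independent Haar distributed elements of $U(q^2)$, with $g_l$ acting on the factors $l$ and $l+1$ of $(\C^q)^{\otimes L}$. The random Floquet circuit is
\[
\bU=(g_1g_3g_5\cdots)(g_2g_4g_6\cdots).
\]

\begin{theorem}[Universality for random circuits]\label{thm:circuit}
Fix $L\ge2$, and let $e^{i\theta_j}$, $-\pi<\theta_j\le\pi$, be the eigenvalues of $\bU$. As $q\to\infty$, the points $N\theta_j/2\pi$ converge to the sine process.
\end{theorem}

Next, let $Y_\alpha$ be finitely many independent $q\times q$ GUE matrices and let $b_\alpha$ be deterministic Hermitian $n\times n$ matrices. Set $N=qn$ and
\begin{equation}\label{ham}
H=\sum_\alpha Y_\alpha\otimes b_\alpha,\qquad \cB[Z]:=\sum_\alpha b_\alpha Zb_\alpha .
\end{equation}
The map $\cB$ replaces the matrix of variances. We assume that
\begin{equation}\label{gap}
\cB[1]=1,\qquad \mathrm{Spec}\big(\cB|_{\{\Tr Z=0\}}\big)\subset[-1+\delta_0,\,1-\delta_0].
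\end{equation}

\noindent\emph{Example 1. Two-body interactions with a central spin.} On $(\C^q)^{\otimes(L+1)}$ let $H=L^{-1/2}\sum_{l=1}^Lh_{0l}$, where the $h_{0l}$ are independent GUE matrices on the spins $0$ and $l$. Then $\cB$ is the average of the $L$ normalized partial traces, and $\delta_0=1/L$. There are $LN^{4/(L+1)}$ random variables.

\medskip
\noindent\emph{Example 2. Qubits coupled to a quantum dot.} Let the $b_\alpha$ be the $3\ell$ Pauli matrices of $\ell$ qubits, divided by $\sqrt{3\ell}$. Then \eqref{gap} holds with $\delta_0=2/(3\ell)$. The next theorem allows the dot to contain an arbitrarily small fixed fraction of all the qubits.

\medskip
We write $\av B=N^{-1}\Tr B$. We write $\xi\prec\zeta$ if $\P(|\xi|>N^c\zeta)\le N^{-C}$ for all $c,C>0$ and large $N$. The matrix \eqref{ham} has the form $\sum_a\xi_aA_a$ with Hermitian $A_a$ and independent standard real Gaussians $\xi_a$.

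\begin{theorem}[Local law and universality for Hamiltonians]\label{thm:ham}
There is an absolute constant $c_0>0$ with the following property. Suppose that $n\le q^C$ for some fixed $C$, and that \eqref{gap} holds with $\delta_0\ge q^{-c_0}$. Let $\varrho$ be the semicircle density, $m$ its Stieltjes transform, and $I=(-2,2)$. Denote the eigenvalues and normalized eigenvectors of $H$ by $\lambda_i,\psi_i$. For every compact $I_0\subset I$ and every small $\tau>0$ there is $c>0$ such that the following holds as $N\to\infty$.
\begin{enumerate}
\item[(i)] $|\av{(H-z)^{-1}}-m(z)|\prec N^{-c}$ for $\re z\in I_0$ and $N^{-1+2\tau}\le\im z\le10$.
\item[(ii)] For all $i\ne j$ with $\lambda_i\in I_0$ and $|\lambda_i-\lambda_j|\le N^{-1+\tau}$,
\[
\sum_a|\psi_i^*A_a\psi_j|^2+\sum_a|\psi_i^*A_a\psi_i-\psi_j^*A_a\psi_j|^2\prec N^{-1+3\tau}.
\]
\item[(iii)] Let $E$ be independent of $H$ and uniform on an interval in $I_0$ of length at least $N^{-1/4}$. Then the points $N\varrho(E)(\lambda_i-E)$ converge to the sine process.
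\end{enumerate}
\end{theorem}

Both theorems follow from a criterion that involves a single mesoscopic scale. Let $W=\sum_a\xi_aA_a$ be any Gaussian Hermitian matrix with $\sum_aA_a^2=1$. We may assume that there are at most $N^2$ terms. Write the $N\times N$ GUE matrix as $\sum_b\xi_bA_b^0$. Given a Hermitian matrix $H$ with Green's function $G(z)$, an energy $E$, a scale $\eta$ and a real vector $u=(u_a)$, define
\begin{equation}\label{norm}
\begin{gathered}
K=N\eta,\qquad Q=|H-E-i\eta|^{-1/2},\qquad P=\eta Q^2,\qquad U(z)=Q^{-1}G(z)Q^{-1},\\
X_a=\sqrt\eta\,Q(A_a-u_a)Q,\qquad X_b^0=\sqrt\eta\,QA_b^0Q .
\end{gathered}
\end{equation}
One should think of $0\le P\le1$ as the projection onto a window of $K$ levels, and of $X_a$ as the compression of $A_a$ to this window. A \emph{cone} at $(E,\eta)$ is a set
\[
\{z:\ |\im z|\ge C^{-1}(\eta+|\re z-E|),\ |z|\le N^C\}.
\]
Estimates ``in cones'' are uniform on this set for each fixed $C$. For example, $\|U(z)\|=O(1)$ in cones. Define
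\begin{equation}\label{maps}
\begin{aligned}
\cF[B]&=\sum_aX_aBX_a,& \cF^0[B]&=K^{-1}P\Tr(PB),& \cD&=\cF-\cF^0,\\
\cC[B]&=\sum_aX_a\Tr(X_aB),& \cC^0[B]&=K^{-1}PBP,& \cD^c&=\cC-\cC^0 .
\end{aligned}
\end{equation}
The maps $\cF^0,\cC^0$ are $\cF,\cC$ for the family $X^0_b$. On $\C^N\otimes\C^N$ let
\[
D_+=\sum_aX_a\otimes X_a^T-\sum_bX^0_b\otimes (X_b^0)^T,\qquad
D_-=\sum_aX_a\otimes X_a-\sum_bX^0_b\otimes X_b^0 .
\]
Then $D_+$ is the matrix of $\cD$, and $D_-$ and $\cD^c$ have the same entries in a different order. Finally, let $\Xi_1,\Xi_2,\dots$ be copies of $\sum_a\xi_aX_a$ with new independent Gaussian coefficients, and set
\[
\cE_j=\cD\big[U(z_0)\,\Xi_1\,U(z_1)\cdots\Xi_j\,U(z_j)\big],\qquad j\ge0 .
\]
We denote the unnormalized Schatten norms by $\|\cdot\|_r$ and the operator norm by $\|\cdot\|$. Maps on matrices are regarded as operators on the Hilbert--Schmidt space.

\begin{theorem}[Universality from one mesoscopic scale]\label{thm:crit}
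Let $\varrho$ be a probability density that is smooth and positive on an open interval $I$, with Stieltjes transform $m$. Let $H_0$ be Hermitian and independent of $W$, with $\|H_0\|\le N^C$. Let $\e>0$ and $N^{-1+\e}\le\eta\le N^{-\e}$. Suppose that the above quantities for $H_0$ and $u=0$ satisfy
\begin{equation}\label{hyp}
|\av{G(z)}-m(z)|+\|D_\pm\|+K^{-1}\|D_+\|_2+\|\cE_j\|\prec N^{-\e},\qquad \Tr\cF[1]\prec K,
\end{equation}
for each fixed $j\ge0$, in cones, and locally uniformly in $E\in I$. Then (i)--(iii) of Theorem \ref{thm:ham} hold for $H=H_0+\sqrt\eta\,W$.
\end{theorem}

The proof has three steps. \emph{Step 1.} We propagate \eqref{hyp} to the scale $N^{-1+\tau}$ (Sections \ref{sec:law}--\ref{sec:cov}). \emph{Step 2.} On this scale we replace the remaining noise by a GUE matrix (Section \ref{sec:univ}). \emph{Step 3.} We verify \eqref{hyp} for the two models (Section \ref{sec:init}).

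\medskip
\noindent\emph{Convention.} The constants $C,c$ may change from line to line. All our random variables have polynomially bounded moments, so bounds with $\prec$ are equivalent to bounds on all moments up to factors $N^c$. By a grid argument they hold simultaneously for all spectral parameters and times.

\section{Proof of the local law}\label{sec:law}

We add the noise in a bounded number of steps. Each step divides the scale by $R=N^\delta$. Fix $0<\tau\le\e/3000$, let $\fe=N^{-\e/30}$, and fix an even $p\ge4$ with $N^{4/p}\le\fe^{-1}$. We write
\[
\xi\lea\zeta\quad\text{if}\quad\xi\prec R^C\zeta\ \text{ with $C$ depending only on $p$}.
\]
Only finitely many such exponents will occur. Let $C_*\ge1$ exceed all of them, put $\Lambda=R^{C_*}$, and choose $\delta>0$ so small that
\begin{equation}\label{Lam}
\Lambda^{100p}\le\min\{\fe^{-1/p},N^\tau\}.
\end{equation}
We use two sets of control parameters, the first for wide windows and the second for narrow ones:
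\[
\begin{array}{llllll}
\text{type I:}&\mu=\fe,&\gamma=\fe^4,&x=K\fe^{20}+\fe^{1/2},&J=20p,&\nu=(\fe x/K)^{1/2};\\[2pt]
\text{type II:}&\mu=\fe^{1/4},&\gamma=\fe^{1/4},&x=\fe^{1/4},&J=1.&
\end{array}
\]
Let $\cM[B]$ be the vector $(K^{-1}\Tr X_aB)_a$, with Euclidean norm $|\cM[B]|$. Note that $\cM^*\cM=K^{-2}\cC$. The symbol $\cD^\#$ stands for either $\cD$ or $\cD^c$.

\begin{definition}\label{def:good}
A random matrix $H$ is \emph{good on scale $\eta$}, of type I or II, if for each $E\in I$ there is a random vector $u=u(E)$ with $|u|\prec1$ such that, in cones and locally uniformly in $E$,
\begin{gather}
|\av{G(z)}-m(z)|\prec R^{-1},\qquad \Tr\cF[1]\prec K,\label{G1}\\
\|D_\pm\|_p\prec\mu,\qquad\|D_+\|_2\prec x,\label{G2}\\
\|\cE_j\|_p\prec\gamma\Lambda^{-2j}\qquad(0\le j<J),\label{G3}
\end{gather}
and all matrices $B,B'$ of the form $U(z)PU(\wt z)$ satisfy
\begin{align}
\text{type I:}&\quad|\cM[B]|\prec\nu;\label{G4}\\
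\text{type II:}&\quad K^{-1/2}\|\cD^\#[B]\|_2\prec x\Lambda^{-1},\qquad K^{-1}|\Tr B'\cD^\#[B]|\prec x\Lambda^{-2}.\label{G5}
\end{align}
\end{definition}

Moving $E$ by $O(\eta)$ changes $Q$ by a bounded factor with bounded inverse. So these estimates persist under such a move, with the same $u$.

\begin{proposition}\label{prop:step}
Let $H$ be good on a scale $\eta\le N^{-\e}$, either of type I with $K\ge\fe^{-19}$ or of type II with $K\ge N^\tau$. Let $W$ be independent of $(H,u)$ and let $\frac12\le t_*\le1$. Then $H+\sqrt{t_*\eta}\,W$ is good of the same type on scale $\wh\eta=\eta/R$.
\end{proposition}

This will be proved in Sections \ref{sec:flow} and \ref{sec:cov}. We often use the elementary inequality
\begin{equation}\label{dyadic}
Q^2\le C\sum_{0\le k\le C\log N}\im G(E+i2^k\eta).
\end{equation}
Together with the bound on $\av G$, it gives $\Tr P\prec K$. Hence $\|P\|_r\prec K^{1/r}$ for $r\ge1$. We also have
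\begin{equation}\label{Cb}
\|\cC^0\|\le K^{-1},\qquad\|\cC\|\le\|D_+\|_2+K^{-1},\qquad|\cM[U(z)PU(\wt z)]|^2\prec\|\cC\|/K .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:crit} (i), (ii)]
Since $N^{-\e}=\fe^{30}$, it follows from \eqref{hyp} and \eqref{Cb} that $H_0$ is good of type I on scale $\eta$. Apply Proposition \ref{prop:step} repeatedly with $t_*=1-1/R$. The variance that remains to be added then always equals the current scale.

Once $K<\fe^{-19}$ we have $\|D_+\|_2\prec\fe^{1/2}$. Since $\|\cD^\#\|\le\|D_+\|_2$ and $\|B\|_2\prec\sqrt K$, the matrix is then good of type II. We continue with this type until $N^\tau\le K<RN^\tau$, and take $t_*=1$ in the last step. The number of steps is at most $1/\delta$, so $H$ is good on the final scale $\eta$. Now (i) is the first bound in \eqref{G1}. The second bound gives
\[
\sum_{i,j:\ |\lambda_i-E|,|\lambda_j-E|\le2\eta}\ \sum_a|\psi_i^*(A_a-u_a)\psi_j|^2\le C\eta\Tr\cF[1]\prec K^2/N .
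\]
Applying this on a grid of energies proves (ii).
\end{proof}

\section{The resolvent flow and the self-energy}\label{sec:flow}

In this section and the next we fix $E$ and assume the hypotheses of Proposition \ref{prop:step}. The matrices $Q,P,X_a$ are those of the initial matrix $H$, and they do not change along the flow. Set
\[
\kappa^2=\frac{x+K^{-1}}K,\qquad\theta=\kappa+\gamma^{1/2},\qquad\vartheta=\theta+\mu^{1/2}+K^{-1/2}.
\]
By \eqref{Lam}, $\vartheta\le\Lambda^{-10}$ for both types. For type I we have $\kappa\le\fe^9$ and $\theta\le2\fe^2$.

We first collect some consequences of goodness. By \eqref{dyadic}, $1\le C\sum_k\im U(E+i2^k\eta)$. Applying the positive map $\cF=\cD+\cF^0$ and using \eqref{G3} with $j=0$, we get
\begin{equation}\label{col}
\|\Pi\cF[1]\Pi\|+\|\Pi\cF^0[1]\Pi\|\prec\gamma+\|\Pi P\Pi\|\le2
\end{equation}
for every orthogonal projection $\Pi$. The maps $\cF,\cF^0$ are completely positive, so $\cD\otimes\mathrm{id}$ is bounded by $O_\prec(1)$ in the operator norm of matrices. In the Hilbert--Schmidt norm it is bounded by $\|D_+\|$. Riesz--Thorin interpolation gives the basic gain
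\begin{equation}\label{gain}
\|(\cD\otimes\mathrm{id})[B]\|_r\prec\mu^{2/r}\|B\|_r,\qquad2\le r\le\infty .
\end{equation}
By \eqref{Cb}, $\|\cC\|+\|\cC^0\|\prec K\kappa^2$. For $\im z=\eta$ we have $\cM[U(z)PU(\bar z)]=\eta^{-1/2}\av{\im G(z)(A_a-u_a)}_a$. Using the same $z$ for two nearby energies, we obtain from \eqref{Cb} that
\begin{equation}\label{ucont}
|u(E)-u(\wt E)|\prec\sqrt\eta\,\kappa\qquad\text{if }|E-\wt E|\le\eta .
\end{equation}

\subsection{The flow}

Let $\beta_a$ be independent Brownian motions, and set
\[
H_t=H+\sqrt\eta\sum_a\beta_a(t)(A_a-u_a),\qquad 0\le t\le t_*,\qquad\sigma=t_*\eta .
\]
From now on $z,\wt z$ lie in a cone at $(E,\wh\eta)$. Let $\omega=\omega(z)$ be the unique solution of $\omega=z+\sigma\av{G(\omega)}$ in the half-plane of $z$. It is holomorphic in $z$ \cite{Bi}. The characteristic $z_t=\omega-t\eta\av{G(\omega)}$ runs from $\omega$ to $z$.

\begin{lemma}\label{lem:char}
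With probability at least $1-N^{-C}$, the point $\omega$ lies in a cone at $(E,\eta)$, and
\[
|\omega-z|\le C\eta,\qquad|\omega'(z)|\le2,\qquad|z-\wt z|\le2|z_t-\wt z_t| .
\]
\end{lemma}

\begin{proof}
The disc of radius $c\sigma$ about $z+\sigma m(z)$ lies in a cone at $(E,\eta)$. On it, $\av{G(\omega)}=m(z)+o(1)$ by \eqref{G1}, and $\sigma\partial_\omega\av{G(\omega)}=o(1)$ by Cauchy's estimate. So $\omega\mapsto z+\sigma\av{G(\omega)}$ is a contraction of this disc, which proves all claims but the last. Let $\zeta=\sigma\av{G(\omega)G(\wt\omega)}$. Since $\sigma\av{|G(\omega)|^2}\le1$, we have $|\zeta|\le1$. Finally, $z_t-\wt z_t=(\omega-\wt\omega)(1-\zeta t/t_*)$ and $|1-\zeta|\le2|1-s\zeta|$ for $0\le s\le1$.
\end{proof}

Let $G_t=(H_t-z_t)^{-1}$ and $U_t=U_t(z)=Q^{-1}G_tQ^{-1}$. We abbreviate $U_t(\wt z)$ by $\wt U_t$. Note that $U_0=U(\omega)$ is covered by Definition \ref{def:good}. By It\^o's formula,
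\begin{equation}\label{ito}
\rd U_t=-\sum_aU_tX_aU_t\,\rd\beta_a+U_t\Upsilon_tU_t\,\rd t,\qquad
\Upsilon_t=\cD[U_t]+e_tP,\qquad e_t=\av{G_t}-\av{G_0}.
\end{equation}

\begin{lemma}\label{lem:apriori}
We have $\|U_t\|\prec R$ and $\|U_t-U_0\|_2\lea\sqrt K$.
\end{lemma}

\begin{proof}
Write $U_t^{-1}=Q(H-z_t)Q+\Xi$ with $\Xi=\sum_a\beta_a(t)X_a$. Let $\Pi$ be the spectral projection of $H$ onto $\{|\lambda-E|>y\}$, where $y=N^c\eta$ and $c$ is arbitrarily small. By \eqref{col} and \eqref{khin}, $\|\Xi\|\prec1$ and $\|\Pi\Xi\Pi\|^2\prec\gamma+\eta/y$. On the range of $\Pi$, the normal matrix $Q(H-z_t)Q$ is bounded below in modulus. Hence the block $\Pi U_t^{-1}\Pi$ has a bounded inverse. Moreover, $\|\Pi^\perp U_t\Pi^\perp\|\le2y/|\im z_t|$. The Schur complement formula now gives
\begin{equation}\label{schur}
\|U_t\|\le C(1+\|\Xi\|)^2(1+y/|\im z_t|),
\end{equation}
which is the first claim. For the second, use $U_t-U_0=-U_0(\Xi+t\av{G_0}P)U_t$ and $\|\Xi\|_2^2\prec\Tr\cF[1]\prec K$.
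\end{proof}

\subsection{The self-energy}

Expansion controls $\cD[U_t]$ directly only in the Hilbert--Schmidt norm, whereas we need its operator norm. The fluctuation of $\cE_j$ is governed by $\cE_{j+1}$. The next lemma closes this hierarchy: for long words, expansion alone suffices.

\begin{lemma}\label{lem:long}
Let $J\ge1$ and let $S_0,\dots,S_J$ be contractions independent of the Gaussian coefficients of the $\Xi_i$. Put $B=S_0\Xi_1S_1\cdots\Xi_JS_J$. Then
\[
K^{-1}|\Tr PB|\prec\kappa,\qquad\|\cD[B]\|\prec\kappa+N^{1/2p}\mu^{J/2p}.
\]
\end{lemma}

\begin{proof}
Given $\Xi_2,\dots,\Xi_J$, the variable $K^{-1}\Tr PB$ is Gaussian with variance $O_\prec(K^{-2}\|\cC\|\|P\|_2^2)=O_\prec(\kappa^2)$. This proves the first claim and bounds $\cF^0[B]$.

For $\cF[B]$ we use \eqref{khin2}. We must bound the block matrix $M$ with entries $\cF[S_0X_{a_1}S_1\cdots X_{a_J}S_J]$, where some of the $a_i$ label rows and the others label columns. Passing to the adjoint, we may assume that at least $J/2$ of them label columns. The block row $(X_a)_a$ has norm $O_\prec(1)$, so $\|MM^*\|\prec\|\Phi\|$, where $\Phi$ is built as follows. Start from the block matrix $Z=(X_aX_{a'})_{a,a'}$. For $i=J,\dots,1$, conjugate every block by $S_i$, and then
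\begin{itemize}
\item if $a_i$ labels columns, apply $\cF$ to every block;
\item if $a_i$ labels rows, replace every block $Z'$ by $(X_bZ'X_{b'})_{b,b'}$.
\end{itemize}
Conjugation and the second operation have norm $O_\prec(1)$ on every Schatten class, and $\|Z\|_p\prec N^{1/p}$. If each $\cF$ is replaced by $\cD$, the result therefore has norm $O_\prec(N^{1/p}\mu^{J/p})$ by \eqref{gain}.

The error in this replacement is a signed sum of at most $2^J$ terms, in each of which some of the maps $\cF$ are replaced by $\cF^0$. Consider the first $\cF^0$ to be applied. Its output is $P\otimes\Gamma$, where
\[
\Gamma_{\alpha\alpha'}=K^{-1}\sum_v\Tr\big(PY_{v\alpha}Y_{v\alpha'}^*\big).
\]
Here $v$ lists the column indices used so far, $\alpha=(a,\mathbf b)$ lists $a$ and the row indices used so far, and $Y_{v\alpha}$ is the corresponding word, whose rightmost letter is $X_a$. For a unit vector $(c_\alpha)$ we have $\sum_{\mathbf b}\|\sum_ac_{a\mathbf b}X_a\|_2^2\le\|\cC\|$. Each further letter multiplies this array from the left by the block row or block column $(X_b)_b$. Hence $\sum_v\|\sum_\alpha c_\alpha Y_{v\alpha}\|_2^2\prec\|\cC\|$, that is, $\|\Gamma\|\prec\kappa^2$. The remaining operations increase the operator norm by at most $O_\prec(1)$.
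\end{proof}

Let $\cE_j(t)$ be defined as $\cE_j$, with each $U(z_i)$ replaced by $U_t(z_i)$.

\begin{lemma}\label{lem:self}
We have $\|\cE_j(t)\|_p\prec\gamma\Lambda^{-2j}$ for $j<J$. Moreover,
\begin{equation}\label{ups}
|e_t|+\|\Upsilon_t\|+K^{-1/2}\|\Upsilon_t\|_2+K^{-1/2}\|\cD[U_t]\|_2\lea\theta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{G1}, $\|\cD[B]\|_1\prec K\|B\|$. Therefore
\begin{equation}\label{HSint}
\|\cD[B]\|_2^2\prec K\|B\|\,\|\cD[B]\| .
\end{equation}
With Lemma \ref{lem:apriori} this gives the preliminary bound $\|\cD[U_t]\|_2\le\|\cD[U_0]\|_2+\|\cD\|\|U_t-U_0\|_2\lea\sqrt K\vartheta$.

We start with $e_t$, say for $\im z>0$. From \eqref{ito},
\[
\rd e_t=\rd M_t+K^{-1}\Tr\big(U_tPU_t\,\cD[U_t]\big)\rd t+\eta\av{G_t^2}e_t\,\rd t,
\]
where the martingale $M$ has quadratic variation $\lea\kappa^2$. As long as $|e_s|\le1/R$,
\[
\int_0^t\eta|\av{G_s^2}|\,\rd s\le\int_0^t\frac{\eta(\im\av{G_0}+1/R)}{\im z_s}\,\rd s\le\log R+C .
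\]
Gronwall's inequality and the preliminary bound then give $|e_t|\lea\vartheta$, so $|e_t|$ never reaches $1/R$. Using H\"older's inequality with exponent $p$ in the middle term instead, we get
\begin{equation}\label{et}
|e_t|\lea\kappa+K^{-1/p}\int_0^t\|\cD[U_s]\|_p\,\rd s .
\end{equation}

Fix a cone and a large moment $r$. Let $a_j$ be the supremum, over $t$ and the spectral parameters, of the $L^r$ norm of $\|\cE_j(t)\|_p$. Put $\varsigma=\fe^8$ for type I and $\varsigma=\sqrt K\kappa x$ for type II. Then $a_J\le\Lambda\varsigma$. For type I this follows from Lemma \ref{lem:long}. For type II it follows from $\|\cD[U_t\Xi_1\wt U_t]\|_2\lea\|\cC\|^{1/2}\|\cD\|_2$.

For $j<J$, apply It\^o's formula to the word inside $\cE_j(t)$. There are four kinds of terms.
\begin{enumerate}
\item The martingale. By \eqref{bdg} its contribution is at most $Ca_{j+1}$.
\item Terms in which a subword $B$ with $k\le j$ letters $\Xi$ is replaced by $U_t\cD[B]\wt U_t$. Here $\cD[B]$ is of the form $\cE_k(t)$. Applying \eqref{gain} to the outer $\cD$ bounds these terms by $\lea\mu^{2/p}\|\cE_k(t)\|_p$.
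\item The same terms with $\cF^0[B]$ in place of $\cD[B]$ and $k\ge1$. They occur only for type I, and are $\lea\kappa N^{1/p}\le\varsigma$ by the first bound of Lemma \ref{lem:long}.
\item Terms $e_t\cD[\cdots U_tPU_t\cdots]$. The matrix has $p$-norm $\lea\mu^{2/p}K^{1/p}$ by \eqref{gain}, and for type II its $p$-norm is also $\lea x\sqrt K$. By \eqref{et} these terms contribute $\lea\varsigma+\mu^{2/p}a_0$.
\end{enumerate}
Thus, for every $c>0$,
\[
a_j\le N^c\gamma\Lambda^{-2j}+\Lambda\big(a_{j+1}+\mu^{2/p}\max_{k\le j}a_k+\varsigma\big).
\]
The number $a_*=\max_{j\le J}\Lambda^{2j}a_j$ therefore satisfies
\[
a_*\le N^c\gamma+\Lambda^{-1}a_*+\Lambda^{2J+1}(\mu^{2/p}a_*+\varsigma).
\]
For both types, \eqref{Lam} gives $\Lambda^{2J+1}\mu^{2/p}\le\Lambda^{-1}$ and $\Lambda^{2J+1}\varsigma\le\gamma$. So $a_*\le3N^c\gamma$, which is the first claim. Now \eqref{ups} follows from \eqref{et} and \eqref{HSint}.
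\end{proof}

\subsection{Linear observables}

\begin{lemma}\label{lem:lin}
There is a decomposition $U_tP\wt U_t=c_t\,U_0P\wt U_0+\Omega_t$, where $|c_t|\le CR$, and $|c_t|\le C$ if $z,\wt z$ lie in the same half-plane. For every linear map $\cL$ into a Hilbert space that is independent of the $\beta_a$,
\begin{equation}\label{lin}
\|\cL[\Omega_t]\|\lea\sqrt K\,\theta\,\|\cL\|_2 .
\end{equation}
Furthermore $\|\cD[U_tP\wt U_t]\|_2\lea\sqrt K\theta$, and for type I we have $|\cM[\Omega_t]|\lea\fe\nu$.
\end{lemma}

\begin{proof}
Let $F(z)=U_t(z)-U_0(z)$. By the resolvent identity,
\[
U_tP\wt U_t=\eta\,\frac{U_t-\wt U_t}{z_t-\wt z_t}=\frac{\omega-\wt\omega}{z_t-\wt z_t}\,U_0P\wt U_0+\eta\,\frac{F(z)-F(\wt z)}{z_t-\wt z_t}.
\]
This defines $c_t$ and $\Omega_t$, and Lemma \ref{lem:char} bounds $c_t$. By the same lemma and Cauchy's estimate in a larger cone, taking these difference quotients costs a factor $CR$. So the bound on $\cD[U_tP\wt U_t]$ follows from \eqref{ups}, and it suffices to prove the other two bounds for $F(z)$ in place of $\Omega_t$.

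By \eqref{ito} and \eqref{ups}, the drift of $\cL[U_t]$ is $\lea\sqrt K\theta\|\cL\|$. Its quadratic variation has density
\[
\sum_a\|\cL[U_tX_aU_t]\|^2\le\|U_t\|^4\min\big\{\|\cC\|\,\|\cL\|_2^2,\ \|\cC\|_2\|\cL^*\cL\|_2\big\}.
\]
The first option gives \eqref{lin}. For $\cL=\cM$ we use the second, with $\|\cC\|_2\prec x+1$ and $\|\cM\|\prec\kappa/\sqrt K$. We get $|\cM[F]|\lea(x+1)/K+\kappa\theta$, and for type I this is at most $\fe\nu$.
\end{proof}

\section{Stability of the covariance: proof of Proposition \ref{prop:step}}\label{sec:cov}

A hat denotes the quantities \eqref{norm} for $(H_{t_*},E,\wh\eta,u)$. Let
\[
T=\wh QQ^{-1},\qquad V_t=\sum_{0\le k\le C\log N}\im U_t(E+i2^k\wh\eta).
\]
Then $\wh X_a=R^{-1/2}TX_aT^*$, and $T^*T\le CV_{t_*}$ by \eqref{dyadic}. We have $\|V_0\|\prec1$ and $\|V_t\|\prec R$.

\subsection{Proof of \eqref{G1} and \eqref{G3}}

We have $\wh\cE_j=R^{-1-j/2}T\cE_j(t_*)T^*$ and $\|T\|^2\prec R$. So \eqref{G3} follows from Lemma \ref{lem:self}. Next, $\av{G_{t_*}}=\av{G(\omega)}+e_{t_*}=m(z)+O_\prec(1/R)$.

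For the trace bound, note that $\wh K^{-1}\Tr\wh\cF[1]\le CK^{-1}\Tr V_{t_*}\cF[V_{t_*}]$. The contribution of $\cF^0$ is $(K^{-1}\Tr PV_{t_*})^2\prec1$. The contribution of $\cD$ is $O_\prec(1)$ as well, because $|\Tr V_0\cD[V_0]|\prec K$ and
\[
\big|\Tr V_t\cD[V_t]-\Tr V_0\cD[V_0]\big|\le\|V_t-V_0\|_2\|\cD[V_t+V_0]\|_2\lea K\theta .
\]

\subsection{Proof of \eqref{G2}}

Let $y,y_c$ be deterministic bounds, in the sense of $\prec$, for $K^{-1/2}\|\cD[U_tP\wt U_t]\|_2$ and $K^{-1/2}\|\cD^c[U_tP\wt U_t]\|_2$.

\begin{lemma}\label{lem:cov}
We have
\begin{align}
\|\wh D_\pm\|_p^p&\prec R^{-p}\mu^p+R^C\mu^p\Big(\vartheta+\mu^{2/p}+K^{-2/p}+\frac{y^2}{\mu^2}+\frac{\kappa N^{2/p}}\mu\Big),\label{Dp}\\
\|\wh D_+\|_2^2&\prec R^{-2}x^2+R^C(\vartheta x^2+y^2+y_c^2).\label{D2}
\end{align}
\end{lemma}

\begin{proof}
Let $D=D_\pm$, and write $B^+=B^T$, $B^-=B$. Since $p$ is even,
\[
\|\wh D\|_p^p\le CR^{-p}\,\Gamma_{t_*},\qquad\Gamma_t=\Tr\big(D\,(V_t\otimes V_t^\pm)\big)^p ,
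\]
and $\Gamma_0\prec\mu^p$. The quantity $\Gamma_t$ is a sum of $O((\log N)^{2p})$ traces, each containing $p$ factors $D$ and $2p$ factors $U_t$. We apply \eqref{ito} to each trace. Put $X^{[1]}=X\otimes1$ and $X^{[2]}=1\otimes X^\pm$.

\emph{First order terms.} The terms with $\Upsilon_t$ are $\lea\theta\mu^p$. For unit vectors $\phi,\psi$,
\[
\sum_a|\phi^*X_a\psi|^2=\phi^*\cF[\psi\psi^*]\phi\le\|\cD\|+K^{-1}.
\]
By convexity,
\begin{equation}\label{weak}
\sum_a|\Tr X_aZ|^2\prec\vartheta^2\|Z\|_1^2\qquad\text{for every matrix }Z.
\end{equation}
Hence the martingale is $\lea\vartheta\mu^p$.

The second order terms have the form
\begin{equation}\label{chord}
\sum_a\Tr\big(X_a^{[i]}\,\Psi\,X_a^{[i']}\,\Psi'\big),\qquad i,i'\in\{1,2\}.
\end{equation}
Here $\Psi$ and $\Psi'$ contain $k$ and $p-k$ factors $D$, where $0\le k\le p/2$. Their other factors are tensor products of matrices of norm $\lea1$.

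\emph{The case $k=0$.} Then $i\ne i'$, and \eqref{chord} is $\Tr(F\Psi')$ with $F=\sum_aX_a\otimes X_a^\pm=D+F^0$. The part $D$ contributes $\lea\mu^{p+1}$. For the sign $-$ we have $\|F^0\|\le1/K$. For the sign $+$, $F^0$ is the rank one map $\cF^0$. Letting the first and the last factor $D$ act on the vector $P$, we bound its contribution by $\lea y^2\mu^{p-2}$.

\emph{The case $k\ge1$.} We first replace the family $X_a$ by $X_b^0$. The difference of the two maps $\Psi\mapsto\sum X^{[i]}\Psi X^{[i']}$ has norm $\|D_+\|$ or $\|D_-\|$ on the Hilbert--Schmidt class, and norm $O_\prec(1)$ for the operator norm. Interpolating to the exponent $p/k$, we see that the replacement costs $\lea\mu^{2/p}\mu^p$.

If the sign is $+$ and $i\ne i'$, the map for the family $X^0_b$ has norm at most $1/K$ on the Hilbert--Schmidt class. The same interpolation gives $\lea K^{-2/p}\mu^p$.

In the other cases we may assume that $i=i'=1$. Indeed, we can exchange the tensor factors and take complex conjugates, and for the sign $-$ we can absorb the flip operator into the right end of $\Psi$ and the left end of $\Psi'$. The term is then
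\begin{equation}\label{planar}
\Tr\big((P\otimes Z)\Psi\big),\qquad Z=K^{-1}\Tr_1\big((P\otimes1)\Psi'\big),
\end{equation}
where $\Tr_1$ is the partial trace. Let $r=p/(p-k)$ and $1/s=1/r-1/2$. By duality, $\|Z\|_r\prec K^{-1/r}\|\Psi'\|_r$. Factor $Z=Z_2Z_1$ with $\|Z_1\|_2\|Z_2\|_s=\|Z\|_r$, and write $\Psi=(S\otimes S')D\Psi''$. Since
\[
\Tr_1F^2=\sum_{a,b}\Tr(X_aX_b)X_a^\pm X_b^\pm\le\|\cC\|\,\|\cF[1]\|,
\]
and likewise for $F^0$, we have $\|\Tr_1D^2\|\prec K\kappa^2$. So \eqref{planar} is at most
\[
\big\|(P^{1/2}S\otimes Z_1S')D\big\|_2\,\big\|\Psi''(P^{1/2}\otimes Z_2)\big\|_2
\lea\sqrt K\kappa\,K^{1/s}\|Z\|_r\|\Psi''\|_{p/k}\lea\kappa N^{2/p}\mu^{p-1}.
\]
In the last step we used $\|\Psi''\|_{p/k}\le N^{2/p}\|\Psi''\|_{p/(k-1)}$. This proves \eqref{Dp}.

For \eqref{D2} we repeat the argument for $D_+$ with exponent $2$. Only \eqref{planar} is treated differently. It equals
\[
K^{-1}\Tr\big[\Tr_1((P\otimes1)\Psi)\,\Tr_1((P\otimes1)\Psi')\big].
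\]
Now $\Psi$ and $\Psi'$ contain one factor $D_+$ each. Up to a transposition and factors $U_t$, each partial trace is of the form $\cD^c[U_tP\wt U_t]$. So this term is $\lea y_c^2$.
\end{proof}

For type I, Lemma \ref{lem:lin} allows us to take $y\lea\fe^2$, and it gives $|\cM[U_tP\wt U_t]|\lea\nu$. Since $\|\cC[B]\|_2\le\|\cC\|^{1/2}K|\cM[B]|$, we can take $y_c\lea K\kappa\nu+K^{-1}\lea\fe^{1/2}x$. Lemma \ref{lem:cov} and \eqref{Lam} then give $\|\wh D_\pm\|_p\prec\mu$ and $\|\wh D_+\|_2\prec x/R$. The value of $x$ on the new scale is at least $x/R$, so \eqref{G2} holds.

For type II, \eqref{G5} and \eqref{lin} allow $y,y_c\lea x/\Lambda+\theta x$. Hence $\|\wh D_\pm\|_p\le\|\wh D_+\|_2\prec x=\mu$ by \eqref{D2}.

\subsection{Proof of \eqref{G5}}

Let $B=R^{-1}U_{t_*}P\wt U_{t_*}$, and let $B'$ be another matrix of this form. Undoing the normalization, we see that the two quantities in \eqref{G5} on the new scale are at most
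\[
\Big(\frac C{RK}\Tr\big(V_{t_*}\cD^\#[B]\,V_{t_*}\cD^\#[B]^*\big)\Big)^{1/2}\qquad\text{and}\qquad K^{-1}|\Tr B'\cD^\#[B]| .
\]
By Lemma \ref{lem:lin}, $B$ is a bounded multiple of $B_0=U_0P\wt U_0$, plus a matrix whose image under $\cD^\#$ has Hilbert--Schmidt norm $\lea\sqrt K\theta x$. The map $\cD^\#$ is symmetric for the trace pairing. So the second quantity is $O_\prec(x\Lambda^{-2}+R^C\theta x)=O_\prec(x\Lambda^{-2})$.

For the first quantity let $Z=\cD^\#[B_0]$. The argument just given shows that $|\Tr U_tP\wt U_tZ|\lea Kx\Lambda^{-2}$. Apply \eqref{ito} to $\Tr(V_tZV_tZ^*)$, whose initial value is $O_\prec(\|Z\|_2^2)$. By \eqref{weak} and \eqref{ups}, the martingale and the terms with $\Upsilon_t$ are $\lea\vartheta\|Z\|_2^2$. The second order terms are $\Tr(\cF[U_tZ\wt U_t]\,\wt U_tZ^*U_t)$. There $\cD$ contributes $\lea\mu\|Z\|_2^2$ and $\cF^0$ contributes $\lea Kx^2\Lambda^{-4}$. Since $\|Z\|_2\prec\sqrt Kx/\Lambda$, the first quantity is
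\[
O_\prec\big(x\Lambda^{-1}+R^C(x\Lambda^{-2}+\vartheta^{1/2}x)\big)=O_\prec(x\Lambda^{-1}).
\]

\subsection{Proof of \eqref{G4}}

For type I we have to update $u$. Let $\wh G$ be the Green's function of $H_{t_*}$, let $\zeta=E+i\wh\eta$, and set
\[
v_a=\frac{\av{\im\wh G(\zeta)(A_a-u_a)}}{\av{\im\wh G(\zeta)}},\qquad M_a(z)=\av{\wh G(z)(A_a-u_a-v_a)} .
\]
We have $\cM[U_{t_*}P\wt U_{t_*}]=\sqrt\eta\,\av{\wh G(z)\wh G(\wt z)(A_a-u_a)}_a$. By Lemma \ref{lem:lin} this vector is $O_\prec(R\nu)$, and it is $O_\prec(\nu)$ if $z=\wt z$. The first bound gives $|v|\prec\sqrt\eta\,\nu$. The same lemma with $\cL=K^{-1}\Tr(P\,\cdot)$ gives $\eta|\av{\wh G(z)^2}|\prec1$. Therefore $|\partial_zM|\prec\nu/\sqrt\eta$.

By the choice of $v$, we have $M(\zeta)=M(\bar\zeta)$. If $z,\wt z$ lie in opposite halves of a cone, we can join them through $\zeta$ and $\bar\zeta$ by two segments of total length $O(|z-\wt z|)$. So in all cases
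\[
\sqrt{\wh\eta}\;\frac{|M(z)-M(\wt z)|}{|z-\wt z|}\prec R^{-1/2}\nu .
\]
This is \eqref{G4} for the vector $u+v$, since $\nu$ increases when $K$ decreases.

Replacing $u$ by $u+v$ subtracts $\wh\eta^{-1/2}v_a\wh P$ from $\wh X_a$, and $\wh\eta^{-1/2}|v|\lea\nu$. This changes $\|\wh D_\pm\|_p$ and $\|\wh\cE_j\|_p$ by $\lea N^{2/p}\nu\le\fe^8$. It changes $\|\wh D_+\|_2$ by $\lea K\kappa\nu+K\nu^2\le3\fe^{1/2}x$, and $\Tr\wh\cF[1]$ by $\lea K\nu$. So \eqref{G1}--\eqref{G3} remain valid.

\subsection{Conclusion of the proof}

The matrix $H+\sqrt\eta\sum_a\beta_a(t_*)A_a$ has the law required in Proposition \ref{prop:step}. It equals $H_{t_*}+s(E)$, where $s(E)=\sqrt\eta\sum_a\beta_a(t_*)u_a(E)$. Since $|s(E)|\prec\sqrt\eta\le1/R$, we have proved all the estimates of Definition \ref{def:good} at the random energy $E+s(E)$.

Apply this on a grid of energies with spacing $\wh\eta$. By \eqref{ucont}, neighbouring shifts differ by $O_\prec(\eta\kappa)$, which is much smaller than $\wh\eta$. So every energy in a compact subset of $I$ is within $\wh\eta$ of a shifted grid point,	and we use the vector constructed for that point. \qed

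\section{Proof of the universality of local statistics}\label{sec:univ}

We prove Theorem \ref{thm:crit} (iii). Run the induction of Section \ref{sec:law}, but take $t_*=\frac12$ in the last step. Then $H=H_1+\sqrt\sigma\sum_a\xi_aA_a$, where $H_1$ is good of type II on a scale $\eta$ with $N^\tau\le K<RN^\tau$, and $\sigma=R\eta/2$. The notation \eqref{norm} now refers to $H_1$.

\medskip
\noindent\emph{Step 1. Dyson Brownian motion.} We use the complex Hermitian version of the following result.

\begin{theorem}[{\cite[Theorem 2.2]{LSY}}]
Let $H_1$ be deterministic with $\|H_1\|\le N^C$. Let $\eta\ge N^{-1+c}$ and $N^c\eta\le\sigma\le N^{-3c}$. Suppose that $C^{-1}\le\im\av{(H_1-z)^{-1}}\le C$ for $|\re z-E|\le N^{-c}$ and $\eta\le\im z\le10$. Let $\varrho_\sigma$ be the density of the free convolution of the spectral measure of $H_1$ with the semicircle law of variance $\sigma$. Then the correlation functions of $H_1+\sqrt\sigma\,\mathrm{GUE}$ at $E$, rescaled by $N\varrho_\sigma(E)$, converge vaguely to those of the sine process.
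\end{theorem}

The hypothesis follows from \eqref{G1}. The fixed point argument of Lemma \ref{lem:char}, with $\im z\downarrow0$, gives $\varrho_\sigma(E)=\varrho(E)+o(1)$. The sine process is determined by its correlation functions, so the rescaled eigenvalues of $H_1+\sqrt\sigma\,\mathrm{GUE}$ converge to it, locally uniformly in $E$.

\medskip
\noindent\emph{Step 2. Comparison.} Let $0\le f\in C_c^\infty(\R)$, and set
\[
F(M)=e^{-\Tr f(N\varrho(E)(M-E))},\qquad
M_s=H_1+\sqrt{s\sigma}\sum_a\xi_a(A_a-u_a)+\sqrt{(1-s)\sigma}\,\mathrm{GUE}.
\]
By the Helffer--Sj\"ostrand formula, $-\log F(M)=\int\Tr(M-z)^{-1}\rd\chi(z)$. The measure $\chi$ is supported in $|z-E|\le C/N$, and $\int|\im z|^{-k}\rd|\chi|\le CN^{k-1}$ for $k\le4$. Let $U=Q^{-1}(M_s-z)^{-1}Q^{-1}$, and let $\wt U$ be the same matrix at $\wt z$. Gaussian integration by parts gives
\[
\frac{\rd}{\rd s}\E F(M_s)=\frac R4\,\E F(M_s)\Big[\frac1{\eta^2}\iint\Tr\big(UPU\,\cD^c[\wt UP\wt U]\big)\rd\chi\,\rd\chi-\frac2\eta\int\Tr\big(UPU\,\cD[U]\big)\rd\chi\Big].
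\]
The proof of \eqref{schur}, with $y=R^2\eta$, shows that $\|U\|\lea\eta/|\im z|$. Let $U_0$ be the normalized Green's function of $H_1$ at $E+i\eta$. As in Lemma \ref{lem:apriori}, $\|U-U_0\|_2\lea\sqrt K\|U\|$. With \eqref{HSint} this gives $\|\cD[U]\|_2\lea\sqrt K(\gamma^{1/2}+x\|U\|)$. Also $\|\cD^c\|\prec x$. It follows that
\[
|\E F(M_1)-\E F(M_0)|\lea K^3\fe^{1/8},
\]
which tends to zero by \eqref{Lam} and the choice of $\tau$. Hence the eigenvalues of $M_1$, rescaled at $E$, converge to the sine process. Note that $M_1=H-\sqrt\sigma\,\xi\cdot u$.

\medskip
\noindent\emph{Step 3. Removing the shift.} Let $E_k=k\eta$ and $s_k=\sqrt\sigma\,\xi\cdot u(E_k)$. For $E\in[E_k,E_{k+1}]$ we may use $u(E_k)$ in Step 2. Thus the eigenvalues of $H$, rescaled at $E+s_k$, converge to the sine process uniformly in $k$ and $E$. Since $|s_k|\prec\sqrt\sigma\le N^{-1/3}$, we may rescale with $\varrho(E+s_k)$ instead of $\varrho(E)$.

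By \eqref{ucont}, $|s_{k+1}-s_k|\prec\sqrt R\,\kappa\eta$, which is much smaller than $\eta$. Let $E_k$ range over the averaging interval in (iii). With probability tending to one, the intervals $[E_k,E_{k+1}]+s_k$ cover that interval, up to gaps, overlaps and end pieces of relative length $o(1)$. Since Laplace functionals are bounded, averaging over $k$ and $E$ proves (iii). \qed

\section{Proof of Theorems \ref{thm:circuit} and \ref{thm:ham}}\label{sec:init}

In both models the space is $\C^q\otimes\C^n$. For the circuit, the first factor is the first spin. We write $\tr_l$ for the normalized partial trace over factor $l$, tensored with the identity on that factor. It is an orthogonal projection on the Hilbert--Schmidt space.

\subsection{Partial traces of polynomials}

We vary the dimension $k$ of the first factor and keep the second factor fixed. The following lemma is an instance of the polynomial method of \cite{CGTvH,CGvH}.

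\begin{lemma}\label{lem:poly}
Consider a noncommutative polynomial of degree at most $d$ with $n\times n$ coefficients, where $n\le q^C$ and $d\ge q^c$. Evaluate it on independent $k\times k$ GUE matrices, and let the $n\times n$ matrix $Z_k$ be its normalized partial trace. Let $Z_\infty$ be the corresponding matrix for free semicircular variables. Let $k_0\ge d^3$ be an integer, and suppose that $\E\|Z_k\|^r\le C_rb^r$ for all $r$ and all $k_0\le k\le k_0^2$. Then $\|Z_k-Z_\infty\|\prec bk_0^2/k$ for $k\ge k_0$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a polynomial of degree $O(d)$, and let $\|\Phi\|$ be its supremum on $[0,1/k_0]$. Markov's inequality for polynomials gives $\|\Phi'\|\le\frac12k_0^2\|\Phi\|$. Each point of the interval is within $k_0^{-2}$ of some $1/k$ with $k_0\le k\le k_0^2$. So $\|\Phi\|$ is at most twice the maximum over these points.

By Wick's formula, $\E\,\phi^*Z_k\psi$ is such a polynomial in $1/k$, with value $\phi^*Z_\infty\psi$ at zero. Hence $\|Z_\infty\|\le Cb$.

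For even $r$, the function $\Phi(1/k)=n^{-1}\E\Tr|Z_k-Z_\infty|^r$ is also such a polynomial. It is a sum over pairings of the letters in $r$ normalized traces. A connected component with $l$ traces and genus $h$ has weight $k^{2-2h-2l}$ \cite{MS}. Subtracting $Z_\infty$ removes exactly the pairings that have a component with $l=1$ and $h=0$. Every other component has weight at most $k^{-l}$. So $\Phi$ vanishes to order $r$ at zero, and
\[
\Phi(1/k)\le k^{-r}\|\Phi^{(r)}\|\le C_r(bk_0^2/k)^r .
\]
Since $r$ is arbitrary and $n\le q^C$, the claim follows.
\end{proof}

\subsection{The initial scale}

Let $\eta=q^{-c_1}$ with a small absolute constant $c_1$, and put $c_0=c_1/2$.

For the Hamiltonian, let $h$ and $W$ be independent copies of \eqref{ham}, and let $H_0=\sqrt{1-\eta}\,h$. Then $H_0+\sqrt\eta\,W$ has the law of $H$.

For the circuit, cyclic permutations and the commutation of distant gates show that $\bU$ is conjugate to $g_1\bV$, where $\bV=g_2g_3\cdots g_{L-1}$. We replace $\bU$ by this matrix and set
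\[
H_0=i(1-\bU)(1+\bU)^{-1},\qquad W=Y\otimes1,\qquad\varrho(E)=\frac1{\pi(1+E^2)},\qquad I=\R,
\]
where $Y$ is an independent GUE matrix on the first spin. Following \cite{CM}, we couple $g_1$ to a GUE matrix $h$ on the first two spins, by giving them the same eigenvectors and matching their ordered eigenvalues. Let $f=e^{2\pi iF}$, where $F$ is the semicircle distribution function. Eigenvalue rigidity for GUE and CUE \cite{EYY2,MM} gives
\begin{equation}\label{couple}
\|g_1-f(h)\|\prec q^{-1}.
\end{equation}
The matrix $h$ has the form \eqref{ham} with $\cB=\tr_2$. If we replace $g_1$ by $f(h)$ and condition on $\bV$, then both models are defined for every dimension $k\le\infty$ of the first factor.

Let $w(\lambda)=|\lambda-E-i\eta|^{-1}$, so that $Q^2=w(H_0)$. Let $\phi$ denote either $w$ or $(\lambda-z)^{-1}$ with $z$ in a cone. Define
\[
\cZ[B]=\tr_1\big(w(H_0)\,(\tr_1B)\,w(H_0)\big),\qquad\cP[B]=\tr_1B-\av B .
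\]
We first compute the case $k=\infty$.

\emph{Hamiltonian.} Since $\cB[1]=1$, every noncrossing pairing of a power of $h$ has weight one. So $\tr_1\phi(H_0)$ is the scalar $\int\phi(\sqrt{1-\eta}\,\lambda)\varrho(\lambda)\rd\lambda$. In $\cZ$, a pairing with $l$ pairs joining the two factors has weight $\cB^l$. Hence
\begin{equation}\label{Z1}
\cZ_\infty=\sum_{l\ge0}w_l^2\,\cB^l,
\end{equation}
where the $w_l$ are the coefficients of $w(\sqrt{1-\eta}\,\cdot)$ in the Chebyshev polynomials orthonormal for $\varrho$. Each of these polynomials times $\varrho$ is bounded by $1/\pi$, so $|w_l|\le C\log q$.

\emph{Circuit.} Here $g=f(h)$ is a Haar unitary. It commutes with the matrices on the spins $3,\dots,L$, and it is free from the matrices on the spins $2,\dots,L$ with amalgamation over the former \cite{MS}. Put $\cT=\tr_2\Ad(\bV)$, where $\Ad(\bV)B=\bV B\bV^*$. We claim that
\[
\tr_1\big(\bU^lB\,\bU^{-l'}\big)=\delta_{ll'}\,\cT^l[B]\qquad(l\ge0,\ l'\in\mathbb Z)
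\]
for $B$ on the spins $2,\dots,L$. For $l\ne l'$ this follows from the symmetry $g\mapsto e^{i\alpha}g$. For $l=l'\ge1$, split the middle factor $\bV B\bV^*$ into $\cT[B]$ and a remainder annihilated by $\tr_2$. The remainder contributes zero by freeness, because only positive powers of $g$ stand to its left and only negative powers to its right. The part $\cT[B]$ commutes with $g$, and the claim follows by induction. Thus $\tr_1\phi(H_0)$ is the scalar $\int\phi\varrho$, and
\begin{equation}\label{Z2}
\cZ_\infty=|w_0|^2+\sum_{l\ge1}|w_l|^2\big(\cT^l+\cT^{*l}\big),
\end{equation}
where the $w_l=O(\log q)$ are the Fourier coefficients of $w(\tan(\cdot/2))$.

In either model, denote the scalar just found by $m_\phi$. We have $m_w=O(\log q)$, and $m_\phi=m(z)+O(\eta)$ for $\phi=(\lambda-z)^{-1}$.

\begin{lemma}\label{lem:init}
Let $W_1,W_2,\dots$ be independent copies of $W$. In both models, for $k=q$ and each fixed $j\ge1$,
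\[
\|\tr_1\phi(H_0)-m_\phi\|+\|\cZ-\cZ_\infty\|\prec\eta,\qquad
\big\|\tr_1\big(G(z_0)W_1\cdots W_jG(z_j)\big)\big\|\prec\eta^{1-j/2}.
\]
\end{lemma}

\begin{proof}
The function $\phi$ is $O(\eta^{-2})$-Lipschitz both in $\lambda$ and in $\arctan\lambda$, and $f$ is Lipschitz. By Jackson's theorem there is a polynomial $\mathsf p_\phi$ in $h$, with $n\times n$ coefficients and of degree at most $d=\eta^{-C}$, such that
\[
\|\mathsf p_\phi-\phi(H_0)\|\le\eta^{10}\quad\text{if }\|h\|\le\log q,\qquad\|\mathsf p_\phi\|\le(2\|h\|)^{2d}\quad\text{otherwise}.
\]
For the circuit, one first approximates by a trigonometric polynomial in $f(h)\bV$, and then approximates $f$. The constant $C$ is absolute, and the same polynomial works for all $k\le\infty$. By \eqref{couple}, it also approximates $\phi(H_0)$ for the Haar gate, up to $O_\prec(\eta^{10})$.

By \eqref{khin} and Gaussian concentration, $\P(\|h\|\ge t)\le e^{-ckt^2}$ for $t\ge\log q$ and $k\le q$. So the event $\|h\|>\log q$ is negligible in all moments when $k\ge d^3$. Apply Lemma \ref{lem:poly} with $k_0=\lceil(2d)^3\rceil$ and $b=\eta^{-2}$. It also applies to $\cZ$, which is approximated by the partial trace of a polynomial with $n^2\times n^2$ coefficients. This proves the first estimate for all $k_1\le k\le q$, where $k_1=\lceil\eta^{-3}k_0^2\rceil$.

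For these $k$ we therefore have $\|\sum_aA_aQ^2A_a\|\le\|\tr_1Q^2\|\prec1$. By \eqref{khin}, $\|QW_iQ\|\prec\eta^{-1/2}$, and hence
\[
\|G(z_0)W_1\cdots W_jG(z_j)\|\prec\eta^{-1-j/2}.
\]
The same bound for subwords shows that replacing every $G(z_i)$ by its polynomial costs $O_\prec(\eta^{8-j/2})$. Apply Lemma \ref{lem:poly} once more, with $k_1$ in place of $k_0$ and with $b=\eta^{-2-j/2}$. This time $Z_\infty=0$, because $W_1$ occurs only once. The second estimate follows if $k_1^2\le\eta^3q$. This holds for a small absolute $c_1$, independent of $j$.
\end{proof}

We now verify \eqref{hyp}. Let $\Delta[B]=\sum_aA_aBA_a-\av B$. In both models, $\Delta=\cP\Delta\cP$ is a contraction of the Hilbert--Schmidt space, and $\|\Delta[B]\|\le2\|\tr_1B-c\|$ for every scalar $c$. Also $\|Q\|^2\le1/\eta$ and
\[
\cE_j=\eta^{1+j/2}\,Q\,\Delta\big[G(z_0)W_1\cdots W_jG(z_j)\big]\,Q .
\]
So Lemma \ref{lem:init} gives $\|\cE_j\|\prec\eta$, $|\av G-m|\prec\eta$ and $\Tr\cF[1]\prec K$. The GUE matrices on the first factor give $\|\sum_aA_a\otimes A_a\|\le1/q$. Hence
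\[
\|D_-\|\le\frac2{q\eta},\qquad\|D_+\|_2\le N\|D_-\|\le\frac{2K}{q\eta^2}.
\]
Finally, $\cD[B]=\eta Q\Delta[QBQ]Q$, so
\[
\|D_+\|\le\eta\|\cP\cZ\cP\|\prec\eta\big(1+\|\cP\cZ_\infty\cP\|\big).
\]
For the Hamiltonian, \eqref{gap} and \eqref{Z1} give $\|\cP\cZ_\infty\cP\|\prec1/\delta_0\le\eta^{-1/2}$.

For the circuit, apply the argument for $\cZ$ in Lemma \ref{lem:init} to the map $B\mapsto\tr_1(g_1(\tr_1B)g_1^*)$. Its value at $k=\infty$ is $\tr_1\tr_2$. All gates have the same law, so
\[
\|\tr_l\Ad(g_l)\tr_l-\tr_l\tr_{l+1}\|\prec\eta\qquad(1\le l<L).
\]
Suppose that $B$ acts trivially on the spins $2,\dots,l$. Using the last estimate for $g_2,\dots,g_l$ in turn, we get
\[
\big\|\cT[B]-\tr_{l+1}\Ad(g_{l+1}\cdots g_{L-1})B\big\|_2\prec\eta\|B\|_2 .
\]
The second matrix acts trivially on the spins $2,\dots,l+1$. Every matrix in the range of $\cT$ acts trivially on spin $2$, and $\cT$ preserves the trace. Hence $\|\cT^{L-1}\cP\|\prec\eta$. Since $\cT$ is a contraction, \eqref{Z2} gives $\|\cP\cZ_\infty\cP\|\prec1$.

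Thus \eqref{hyp} holds in both models for some $\e>0$. We condition on $\|H_0\|\le N^2$. For the Hamiltonian this excludes an event of exponentially small probability, and Theorem \ref{thm:ham} follows from Theorem \ref{thm:crit}. For the circuit it excludes an event of probability $O(1/N)$, because the law of $\bU$ is invariant under multiplication by a phase.

\subsection{Proof of Theorem \ref{thm:circuit}}

Let $E$ be uniform on $[0,N^{-1/4}]$. Put $Z=\sqrt\eta\,W-E$ and $S=H_0+Z$. By Theorem \ref{thm:crit}, the points $N\lambda_j(S)/\pi$ converge to the sine process.

The unitary $v=(1+iZ)(1-iZ)^{-1}$ acts on the first spin and is independent of the gates. Hence $v\bU$ has the same law as $\bU$. We have $\bU=(1+iH_0)(1-iH_0)^{-1}$. With $\psi=(1-iH_0)\varphi$ and $t=\tan(\alpha/2)$, the equation $v\bU\psi=e^{i\alpha}\psi$ becomes
\[
S\varphi=t(1-ZH_0)\varphi,\qquad\text{that is,}\qquad\Big(S-t\,\frac{1+Z^2}{1+tZ}\Big)\varphi=0 .
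\]
With probability tending to one, $\|Z\|\le q^{-c}$. The last matrix is then Hermitian, and its derivative in $t$ is $-1+O(q^{-c})$ for $|t|\le1$. So each of its ordered eigenvalues decreases with speed $1+O(q^{-c})$. Counted with multiplicity, the eigenvalues $e^{i\alpha_j}$ of $v\bU$ near $1$ therefore satisfy
\[
\tan(\alpha_j/2)=\lambda_j(S)\big(1+O(q^{-c})\big).
\]
Hence the points $N\alpha_j/2\pi$ converge to the sine process. \qed

\medskip
\noindent\emph{Remark.} The randomness of $g_2,\dots,g_{L-1}$ was used only to bound the powers of $\cT$. Theorem \ref{thm:circuit} therefore holds for $g_1\bV$ with any deterministic unitary $\bV$ on the spins $2,\dots,L$ such that $\|\cT^l\cP\|\le\frac12$ for some fixed $l$.

\appendix
\section{Moment inequalities}

All dimensions and index sets below have size at most $N^C$. The noncommutative Khintchine inequality (see \cite{Tr}) states that, for deterministic rectangular matrices $M_a$,
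\begin{equation}\label{khin}
\Big\|\sum_a\xi_aM_a\Big\|\prec\Big\|\sum_aM_aM_a^*\Big\|^{1/2}+\Big\|\sum_aM_a^*M_a\Big\|^{1/2}.
\end{equation}
The two terms are the norms of the block row and the block column $(M_a)_a$. Applying \eqref{khin} to $J$ independent Gaussian families in turn, as in \cite{HP}, gives
\begin{equation}\label{khin2}
\Big\|\sum_{a_1,\dots,a_J}\xi^{(1)}_{a_1}\cdots\xi^{(J)}_{a_J}M_{a_1\dots a_J}\Big\|\prec\max_{S\subset\{1,\dots,J\}}\|M^S\| .
\end{equation}
Here $M^S$ is the block matrix with rows labelled by $(a_i)_{i\in S}$ and columns labelled by $(a_i)_{i\notin S}$.

Next, let $M_t=\int_0^t\sum_a\Phi_a(s)\,\rd\beta_a(s)$ be a matrix martingale with $t\le1$. Let $p$ be even and let $r$ be a multiple of $p$. Then
\begin{equation}\label{bdg}
\E\|M_t\|_p^r\le C_{p,r}\sup_{s\le t}\E\Big\|\sum_a\xi_a\Phi_a(s)\Big\|_p^r,
\end{equation}
where the $\xi_a$ are independent of everything else. Indeed, $\|M\|_p^r$ is a polynomial, and by H\"older's inequality its second derivative in the direction $\Phi$ is at most $C_{p,r}\|M\|_p^{r-2}\|\Phi\|_p^2$. The It\^o term is one half of the average over $\xi$ of this derivative at $\Phi=\sum_a\xi_a\Phi_a$. So
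\[
\frac{\rd}{\rd t}\E\|M_t\|_p^r\le C_{p,r}\big(\E\|M_t\|_p^r\big)^{1-2/r}\Big(\E\Big\|\sum_a\xi_a\Phi_a(t)\Big\|_p^r\Big)^{2/r},
\]
and \eqref{bdg} follows by integration.

\begin{thebibliography}{99}
\bibitem{AEK} Ajanki, O., Erd\H os, L., Kr\"uger, T.: Stability of the matrix Dyson equation and random matrices with correlations. \emph{Probab. Theory Related Fields} \textbf{173} (2019).
\bibitem{BBvH} Bandeira, A., Boedihardjo, M., van Handel, R.: Matrix concentration inequalities and free probability. \emph{Invent. Math.} \textbf{234} (2023).
\bibitem{BKP} Bertini, B., Kos, P., Prosen, T.: Random matrix spectral form factor of dual-unitary quantum circuits. \emph{Comm. Math. Phys.} \textbf{387} (2021).
\bibitem{Bi} Biane, P.: On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} \textbf{46} (1997).
\bibitem{BF} Bohigas, O., Flores, J.: Spacing and individual eigenvalue distributions of two-body random Hamiltonians. \emph{Phys. Lett. B} \textbf{35} (1971).
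\bibitem{BH} Bourgade, P., Huang, J.: Loop equations characterize random matrix statistics. arXiv:2607.07617.
\bibitem{CDC} Chan, A., De Luca, A., Chalker, J.T.: Solution of a minimal model for many-body quantum chaos. \emph{Phys. Rev. X} \textbf{8} (2018), 041019.
\bibitem{CGTvH} Chen, C.-F., Garza-Vargas, J., Tropp, J., van Handel, R.: A new approach to strong convergence. arXiv:2405.16026.
\bibitem{CGvH} Chen, C.-F., Garza-Vargas, J., van Handel, R.: A new approach to strong convergence II. The classical ensembles. arXiv:2412.00593.
\bibitem{CEH} Cipolloni, G., Erd\H os, L., Henheik, J.: Eigenstate thermalisation at the edge for Wigner matrices. arXiv:2309.05488.
\bibitem{CM} Collins, B., Male, C.: The strong asymptotic freeness of Haar and deterministic matrices. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{47} (2014).
\bibitem{DYYY} Dubova, S., Yang, F., Yau, H.-T., Yin, J.: Delocalization of non-mean-field random matrices in dimensions $d\ge3$. arXiv:2507.20274.
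\bibitem{EKS} Erd\H os, L., Kr\"uger, T., Schr\"oder, D.: Random matrices with slow correlation decay. \emph{Forum Math. Sigma} \textbf{7} (2019).
\bibitem{ES} Erd\H os, L., Schr\"oder, D.: Phase transition in the density of states of quantum spin glasses. \emph{Math. Phys. Anal. Geom.} \textbf{17} (2014).
\bibitem{EYY} Erd\H os, L., Yau, H.-T., Yin, J.: Bulk universality for generalized Wigner matrices. \emph{Probab. Theory Related Fields} \textbf{154} (2012).
\bibitem{EYY2} Erd\H os, L., Yau, H.-T., Yin, J.: Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} \textbf{229} (2012).
\bibitem{FK} Foini, L., Kurchan, J.: Eigenstate thermalization hypothesis and out of time order correlators. \emph{Phys. Rev. E} \textbf{99} (2019), 042139.
\bibitem{FW} French, J.B., Wong, S.S.M.: Validity of random matrix theories for many-particle systems. \emph{Phys. Lett. B} \textbf{33} (1970).
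\bibitem{HP} Haagerup, U., Pisier, G.: Bounded linear operators between $C^*$-algebras. \emph{Duke Math. J.} \textbf{71} (1993).
\bibitem{Ha} Hastings, M.B.: Random unitaries give quantum expanders. \emph{Phys. Rev. A} \textbf{76} (2007), 032315.
\bibitem{HHW} He, Y., Huang, J., Wang, X.: Bulk universality of random regular graphs. arXiv:2610.08127.
\bibitem{HL} Huang, J., Landon, B.: Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials. \emph{Probab. Theory Related Fields} \textbf{175} (2019).
\bibitem{LY} Lai, X., Yang, F.: Localization lengths for two-dimensional random band matrices: exponential lower bounds. arXiv:2609.24426.
\bibitem{KLW} Keating, J.P., Linden, N., Wells, H.J.: Spectra and eigenstates of spin chain Hamiltonians. \emph{Comm. Math. Phys.} \textbf{338} (2015).
\bibitem{LSY} Landon, B., Sosoe, P., Yau, H.-T.: Fixed energy universality of Dyson Brownian motion. \emph{Adv. Math.} \textbf{346} (2019).
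\bibitem{MM} Meckes, E., Meckes, M.: Spectral measures of powers of random matrices. \emph{Electron. Commun. Probab.} \textbf{18} (2013).
\bibitem{MS} Mingo, J., Speicher, R.: \emph{Free Probability and Random Matrices.} Springer, 2017.
\bibitem{OAI} OpenAI: GOE bulk universality for fixed-degree random regular graphs. Preprint (2026), github.com/openai/math.
\bibitem{SW} von Soosten, P., Warzel, S.: Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} \textbf{24} (2019).
\bibitem{Tr} Tropp, J.: User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} \textbf{12} (2012).
\bibitem{YY} Yau, H.-T., Yin, J.: Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}
\end{document}
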